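\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[colorlinks, linkcolor=blue, citecolor=black]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\def\PP{\mathbb{P}}
\def\CC{\mathbb{C}}
\def\HH{\mathrm{H}}
\def\M{\overline{M}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}

\begin{document}
\title[Stability of $2^{nd}$ Hilbert points in every genus]{Stability of $2^{nd}$ Hilbert points of canonical curves in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth canonical curve of gonality at least five has a GIT stable $2^{nd}$ Hilbert point, unless it is a double or triple cover of a curve of small genus. We also prove stability for every Gieseker-Petri general curve of genus $g\geq 5$. It follows that the GIT quotient is birational to $\M_g$ for all $g\geq5$, and that families of such curves have slope at most $7+6/g$.
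\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The later steps of the Hassett-Keel program for $\M_g$ are expected to come from GIT quotients of finite Hilbert points of canonical curves. The first of these Hilbert points records only the quadrics through the curve. Let $G$ be the corresponding quotient. To compare $G$ with $\M_g$, one has to know which smooth curves are stable.

Alper, Fedorchuk and Smyth showed that the general canonical curve has semistable Hilbert points \cite{AFS}. Fedorchuk and Jensen showed that the $2^{nd}$ Hilbert point is semistable for every curve lying on no quadric of rank at most $3$, and hence for every Gieseker-Petri general curve \cite{FJ}. They stated stability of the general curve as an expectation. Genus $5$ was worked out by Fedorchuk and Smyth \cite{FS}. Our main result gives stability under a much weaker assumption than Gieseker-Petri generality, with no restriction on the genus.

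\begin{theorem}\label{T:main}
Let $C$ be a smooth curve of genus $g$ and gonality at least $5$. Suppose that $2g-2<3kh$ for every map of degree $k\in\{2,3\}$ from $C$ onto a curve of genus $h$. Then the canonical embedding of $C$ has stable $2^{nd}$ Hilbert point.
\end{theorem}

The assumption on covers is empty if $C$ is not a double or triple cover. It is automatic if the gonality is at least $g/3+5$, because a $k$-sheeted cover of a curve of genus $h$ has gonality at most $k(h+3)/2$. It cannot be dropped; see Example \ref{E:double}.

A separate and shorter argument reaches genera $5$ and $6$, as well as all Gieseker-Petri general covers.

\begin{theorem}\label{T:petri}
A smooth canonical curve of genus $g\geq5$ lying on no quadric of rank at most $3$ has stable $2^{nd}$ Hilbert point. In particular, this holds for every Gieseker-Petri general curve of genus $g\geq 5$.
\end{theorem}

The bound on $g$ is optimal, since in genus $4$ the Hilbert point is a single quadric. These theorems fall short of a full classification. They do not decide stability for tetragonal curves, or for double and triple covers with $2g-2\geq3kh$, when the curve lies on a quadric of rank $3$.

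Theorem \ref{T:petri} rests on the invariant divisor found in \cite{FJ}. For Theorem \ref{T:main} we construct monomial bases from chains of products of linear series, a method that goes back to Mumford and Gieseker \cite{Mum,Gie}. The estimates of Section \ref{S:stability} are classical in nature, and closely related ones were applied to slopes of fibred surfaces by Lu and Zuo \cite{LZ}. The main new ingredient is the construction in Sections \ref{S:ruled} and \ref{S:proof}. It treats filtrations whose first steps project the curve into a ruled surface, and it is exact enough to work in every genus.

Finally, we record two applications, proved in Section \ref{S:slopes}.

\begin{corollary}\label{C:applications}
Let $g\geq5$.
\begin{enumerate}
\item The map $\M_g\dashrightarrow G$ is birational. It is defined and injective on the set of curves in Theorems \ref{T:main} and \ref{T:petri}.
\item A family of Deligne-Mumford stable curves over a complete curve, whose general fiber satisfies the assumptions of Theorem \ref{T:main}, has $\delta\leq(7+6/g)\lambda$.
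\end{enumerate}
\end{corollary}

We work over $\CC$.

\section{Stability of $2^{nd}$ Hilbert points}\label{S:stability}

Throughout Sections \ref{S:stability}--\ref{S:proof}, $C$ is a smooth curve of genus $g\geq5$ that is not hyperelliptic, trigonal, or a plane quintic. Thus $C$ has Clifford index at least $2$, and its canonical ideal is generated by quadrics \cite[III.3]{ACGH}. Set $V=\HH^0(K_C)$ and $R=\HH^0(2K_C)$. The $2^{nd}$ Hilbert point is the surjection $\Sym^2V\to R$, or equivalently its kernel $I$.

A one-parameter subgroup of $\SL(V)$ gives a basis $x_1,\dots,x_g$ of $V$ with weights $w_1\geq\dots\geq w_g$ of sum zero. Let $R^t\subset R$ be the span of the monomials of weight at least $t$. The largest total weight of a monomial basis of $R$ is the total weight of this filtration. By the numerical criterion, the Hilbert point is stable if and only if this number is positive for every non-trivial subgroup; see \cite[Section 2]{AFS}, where the opposite sign is used. Adding earlier basis vectors to $x_i$ does not change the filtration. We write
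\[
V_i=\langle x_1,\dots,x_i\rangle,\qquad n_i=\dim V_i^2,
\]
with products taken in $R$.

\subsection{Products of linear series}
Dividing by $x_1$, we regard $V$ and $R$ as subspaces of $\CC(C)$. We call $V_i$ \emph{birational} if it generates $\CC(C)$. The \emph{rank} of a subspace $M$ over a subfield $F$ is $\dim_F FM$, and the \emph{degree} of $F$ is $[\CC(C):F]$. All spaces $A,M$ below are non-zero and finite-dimensional over $\CC$.

If $A\subset F$ and $M$ has rank $\rho$ over $F$, then
\begin{equation}\label{E:rank}
\dim AM\geq\dim M+\rho(\dim A-1).
\end{equation}
For $\rho=1$, this follows by comparing orders of vanishing at a point. In general, filter $M$ by a full flag of $F$-subspaces spanned by elements of $M$.

Now suppose that $A$ has dimension $j\geq3$ and maps a smooth curve $B$ birationally onto a curve of degree $d$. Let $\Gamma$ be a general hyperplane section. For $M\subset\CC(B)$, let $e(M)$ be the dimension of the restriction of $M$ to $\Gamma$. The uniform position principle \cite[III.1--2]{ACGH} gives $e(MM')\geq\min(d,e(M)+e(M')-1)$. Since $\dim AM\geq\dim M+e(AM)$ and $e(A)=j-1$, we obtain
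\begin{equation}\label{E:uniform}
\dim AM\geq\dim M+\min(d,\ j-2+e(M)).
\end{equation}
If $B$ has genus $h$, then $d\geq\min(2j-2,j-1+h)$ by Clifford's theorem and Riemann-Roch. Hence
\begin{equation}\label{E:square}
\dim A^2\geq2j-1+\min(h,j-2).
\end{equation}

\begin{lemma}\label{L:rank}
Let $F\subset\CC(C)$ be a subfield of finite degree $k$.
\begin{enumerate}
\item If $F$ is rational, then $V$ has rank at least $3$ over $F$.
\item If $C$ has gonality at least $5$ and $k\geq4$, then $V$ has rank at least $4$ over $F$.
\item If $C$ has gonality at least $5$, $F$ is rational, and some $\HH^0(K_C-P)$ has rank at most $3$ over $F$, then $C$ is a smooth plane sextic.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Z$ be a general fiber of the map defined by $F$. The rank $\rho$ of $V$ is the number of conditions that $Z$ imposes on $V$. Thus $h^0(Z)=k+1-\rho$ and $h^1(Z)=g-\rho$. If both are at least $2$, then $Z$ has Clifford index $2\rho-k\geq2$. This gives (1) and (2).

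Similarly, if $\HH^0(K_C-P)$ has rank $\rho'\leq3$, then $Z+P$ has Clifford index $2\rho'+1-k$. As $k\geq 5$, this forces $Z+P$ to move in a $g^2_6$. A curve of gonality at least $5$ with a $g^2_6$ is a smooth plane sextic.
\end{proof}

\begin{lemma}\label{L:product}
For $2\leq i\leq g-2$, we have $\dim V_iV\geq g+2i-1$.
\end{lemma}
\begin{proof}
Suppose that $V_i$ is birational (compare \cite[Section 3]{LZ}), and let $L\subset K_C$ be the line bundle it generates. Then $d=\deg L\geq2i-1$ and $e(V)=g-h^1(L)=d-h^0(L)+1$. We have $e(V)\geq i+1$: this is clear if $h^1(L)=1$, and otherwise $d\geq2h^0(L)$. Now apply \eqref{E:uniform}.

Suppose that $V_i$ generates a proper subfield $F$. If $V$ has rank at least $3$ over $F$, apply \eqref{E:rank}. Otherwise the rank is $2$ and $F$ is irrational, so $i\geq3$ and $d\geq i$. One of the two graded pieces $M$ of $V$ has dimension at least $2$. Then $e(M)\geq2$, because $\Gamma$ contains two general points. Apply \eqref{E:uniform} to this piece and \eqref{E:rank} to the other.
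\end{proof}

\subsection{Curves on no quadric of rank three}

\begin{proof}[Proof of Theorem \ref{T:petri}]
Trigonal curves of genus at least $5$ and plane quintics lie on quadrics of rank $3$, so our standing assumptions hold. Gieseker-Petri general curves lie on no such quadric \cite[Section 2]{FJ}. By the same reference, the subspaces $I$ containing a non-zero quadric of rank at most $3$ form the zero locus of an $\SL(V)$-invariant form $\sigma$ in the Pl\"ucker coordinates. In particular, $C$ is semistable.

Suppose that a non-trivial one-parameter subgroup has total weight $0$. Then the Pl\"ucker vector of $I$ converges to that of a graded subspace $I_0$, and $\sigma(I_0)=\sigma(I)\neq0$. The quotient $\Sym^2V/I_0$ is the associated graded space of $R$. Quadrics of rank at most $3$ in $j\geq2$ variables form a cone of dimension $3j-3$. Hence the monomials in any $j\geq2$ of the variables span at least $3j-3$ dimensions of $\Sym^2V/I_0$.

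We claim that the weights of $\Sym^2V/I_0$ form the multiset
\[
\mathcal W=\{w_a+w_c\ :\ a\leq c\leq a+2\},
\]
which has $3g-3$ elements. Fix $t\leq2w_1$, and let $j$ be the last index with $2w_j\geq t$. The elements of $\mathcal W$ that are at least $t$ are those with $c\leq j$, together with an initial part of the list
\[
w_{j-1}+w_{j+1}\ \geq\ w_j+w_{j+1}\ \geq\ w_j+w_{j+2},
\]
where terms with indices out of range are omitted. If this part ends at the first, second, or third term, then the monomials of weight at least $t$ include, respectively, all but two in $x_1,\dots,x_{j+1}$, all but one in $x_1,\dots,x_{j+1}$, or all but three in $x_1,\dots,x_{j+2}$. In every case, $\dim R^t$ is at least the number of elements of $\mathcal W$ that are at least $t$. The same argument in $\Sym^2V/I_0$ applies to the opposite weights. This proves the claim.

Let $m$ be the multiplicity of the lowest weight $w_g$. If $m\geq2$, the claim shows that $V_{g-m}V$ has codimension $3m-3$ in $R$. This contradicts Lemma \ref{L:product} for $m\leq g-2$, and it contradicts $\dim x_1V=g$ for $m=g-1$.

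Thus $m=1$ and $V_{g-1}V\neq R$. The point defined by $V_{g-1}$ then lies on every quadric in $I$, so it lies on $C$. Since these quadrics cut out the tangent line there, $V_{g-1}^2$ has codimension $2$ in $R$.

Take $t=w_{g-4}+w_{g-1}$. Let $N$ be the number of monomials in $x_1,\dots,x_{g-1}$ of weight less than $t$. They involve only $x_{g-3},x_{g-2},x_{g-1}$, so all of them contribute to $\mathcal W$. We see that $R^t$ has codimension at most $N+2$. But $w_{g-2}+w_g$, $w_{g-1}+w_g$ and $2w_g$ are also less than $t$, so the claim gives codimension at least $N+3$. This is a contradiction.
\end{proof}

\section{Monomial bases}\label{S:bases}

From now on, $C$ has gonality at least $5$, so $g\geq7$. By a \emph{monomial of $V_iV_j$} we mean $x_ax_c$ with $a\leq i$ and $c\leq j$. For a monomial basis of $R$, let $\alpha_i$ be the number of its members with both factors in $V_i$, and let $\beta_i$ be the number with at least one factor in $V_i$. Define the \emph{defects}
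\[
\delta_i=6i-\alpha_i-\beta_i,\qquad 1\leq i\leq g-1.
\]
Note that $\delta_{g-1}$ is the total number of factors $x_g$ in the basis. The weight of the basis is
\begin{equation}\label{E:weight}
\sum_{i=1}^{g-1}(w_i-w_{i+1})\Bigl(\frac{6i}{g}-\delta_i\Bigr).
\end{equation}
We allow random bases, in which case $\alpha_i,\beta_i,\delta_i$ denote expected values. If \eqref{E:weight} is positive for a random basis, then it is positive for some basis.

\begin{prop}\label{P:criterion}
There is a monomial basis of positive weight if some random basis satisfies one of the following conditions.
\begin{enumerate}
\item $\delta_i\leq2$ for $i\leq g-2$, and $\delta_{g-1}\leq4$.
\item $g=10$, $\delta_1\leq3/2$, $\delta_8\leq3$, $\delta_9\leq4$, and for each $2\leq i\leq7$ either $\delta_i\leq2$, or $\delta_i\leq3$ and $\dim V_iV\geq18+i$.
\end{enumerate}
\end{prop}
\begin{proof}
Build a second basis along the chain $V_1V\subset V_2V\subset\dots\subset R$. Its defects satisfy $\delta'_i\leq5i-\dim V_iV$. By Lemma \ref{L:product},
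\[
\delta'_1\leq5-g,\qquad \delta'_i\leq3i+1-g\quad(2\leq i\leq g-2).
\]
Moreover, $\delta'_{g-1}\leq g+1$, as for any monomial basis.

In case (1), use the second basis with probability $2/g$, and the given one otherwise. All defects are then at most $6i/g$, strictly so for $2\leq i\leq g-2$. We are done unless $w_2=\dots=w_{g-1}$. In that case, complete $x_1^2,x_1x_2,\dots,x_1x_{g-1}$ using members of a basis with $\delta_{g-1}\leq4$. The result has $\delta_1\leq6-g$ and $\delta_{g-1}\leq4$, so \eqref{E:weight} is positive.

In case (2), use the second basis with probability $1/7$. We need $6\delta_i+\delta_i'<21i/5$. We have $\dim V_2V\geq14$ by \eqref{E:rank} and Lemma \ref{L:rank}. So the left side is at most $4,8,33,35$ for $i=1,2,8,9$, and at most $\max(3i+3,4i)$ for $3\leq i\leq7$.
\end{proof}

We call a random basis \emph{good} if it satisfies condition (1).

Let $b\geq2$ be the last index such that $V_b$ is not birational. Let $r_0\geq3$ be the last index such that $V_{r_0}$ has rank at most $2$ over some rational subfield, and fix such a subfield $F_0$. Lemma \ref{L:rank} gives $r_0\leq g-2$. We also have $b\leq g-2$, since otherwise $C$ would be a double cover of a curve of genus at most $1$.

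\begin{lemma}\label{L:squares}
\hfill
\begin{enumerate}
\item We have $n_j\geq3j-3$ if $j>b$. The same holds if $b<r_0$, $j\leq r_0$, and $V_j$ has rank $2$ over $F_0$.
\item We have $n_j\geq3j-2$ if $\max(b,r_0)<j<g$, unless $j=6$ and $V_6$ maps $C$ into a Veronese surface. In this \emph{Veronese case}, $n_6=15$ and $g\geq8$; if $g=8$, then $V_6$ has no base points.
\end{enumerate}
\end{lemma}
\begin{proof}
The first statement in (1) is \eqref{E:square}. For the second, write $F_0V_{r_0}=F_0+F_0\theta$. Since $V_{r_0}$ is birational, $\theta$ has degree at least $5$ over $F_0$. If $V_j$ has graded pieces of dimensions $x,y$, then the three graded pieces of $V_j^2$ have dimensions at least $2x-1$, $x+y-1$ and $2y-1$.

For (2), the image of $C$ under $V_j$ has degree at least $2j-1$, by Clifford's theorem. Suppose that $n_j=3j-3$. Then $\Gamma$ imposes $2j-3$ conditions on quadrics, and every quadric through $\Gamma$ lifts to a quadric through the curve. By Castelnuovo's lemma, the curve lies on a surface of minimal degree \cite[III.2]{ACGH}. If this surface is a scroll or a cone, then $V_j$ has rank at most $2$ over the field of the ruling, contrary to $j>r_0$.

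So it is the Veronese surface. Then $C$ has a plane model of degree $d\leq g-1$. As the gonality is at least $5$, either $d\geq7$ or $C$ is a smooth plane sextic. The remaining assertions follow.
\end{proof}

The \emph{plain order} sorts the monomials $x_ax_c$, $a\leq c$, first by $c$ and then by $a$. The \emph{standard order} is obtained from it by moving $x_{g-1}^2$ to just before $x_{g-1}x_g$. To \emph{complete} an independent set of monomials, we run through all monomials in the standard order and add each one that is independent of those already chosen. The \emph{standard basis} is the completion of the empty set.

The monomials of $V_{j-1}V_j$, for $j\leq g-1$, form an initial segment, and they span at least $n_j-1$ dimensions. The monomials of $V_{g-2}V$ also form an initial segment. Hence the standard basis satisfies
\begin{equation}\label{E:beta}
\beta_i\geq n_j-\binom{j-i+1}{2}\quad(i<j\leq g-1),\qquad \beta_{g-2}\geq3g-5.
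\end{equation}

\begin{lemma}\label{L:standard}
The standard basis has $\delta_{g-1}\leq4$. Suppose that $i\leq g-2$, that $V_i$ has rank at least $2$ over $F_0$, and that $i\geq b$ or $b<r_0$. Then $\beta_i\geq3i+1$. In particular, $\delta_i\leq2$ for such $i$ whenever $n_i\geq3i-3$.
\end{lemma}
\begin{proof}
Since $\dim V_{g-2}V_{g-1}\geq n_{g-1}-1\geq3g-6$, at most three members involve $x_g$. So $\delta_{g-1}\leq4$.

If $i+2>r_0$, the bound on $\beta_i$ follows from \eqref{E:beta} and Lemma \ref{L:squares}(2). We use $j=i+2$, except that we use $j=7$ when $i=4$ in the Veronese case.

If $i+2\leq r_0$, then $b<r_0$. At least $3i$ members in $V_{i+2}^2$ have a factor in $V_i$. Write $F_0V_i=F_0+F_0\theta$ and $\eta=x_{r_0+1}\notin F_0V_i$. The elements $\eta$ and $\theta\eta$ cannot both lie in $F_0+F_0\theta+F_0\theta^2$. Thus $V_i\eta\not\subset V_{r_0}^2$, which gives one more member with a factor in $V_i$.
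\end{proof}

This already settles the covers of small degree.

\begin{prop}\label{P:covers}
Suppose that $V_b$ generates the function field of a curve of genus $h\geq1$, and that $b\leq2h$. Then the standard basis is good.
\end{prop}
\begin{proof}
By Lemmas \ref{L:squares} and \ref{L:standard}, only $i\leq b$ needs attention. Let $b'\geq2$ be the last index such that $V_{b'}$ generates a smaller field than $V_b$. Let $c_i$ be the number of factors from $V_i$ among the members lying in $V_b^2$. Then $c_i\geq n_i+n_{i+1}-1$ for $i<b$, and $c_b=2n_b$.

For $i\leq b'$, use $n_i\geq2i-1$ and the fact that all $x_ax_{b'+1}$ with $a\leq b'$ are members. For $i>b'$, use \eqref{E:square}. We find
\begin{equation}\label{E:genus}
\begin{aligned}
c_i&\geq4i&&(i\leq b'),\\
c_i&\geq4i-1+2\min(h,i-2)&&(b'<i<b),\\
c_b&\geq4b-2+2\min(h,b-2).
\end{aligned}
\end{equation}
All $x_ax_{b+1}$ with $a\leq b$ are members as well, so $\delta_i\leq5i-c_i$. For $i\leq b'$ we have the sharper bound $c_i\geq5i-2$, by the same count. Since $b\leq2h$, these bounds give $\delta_i\leq2$, except when $i=b=3$. In that case $n_3=6$, and Lemma \ref{L:standard} applies.
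\end{proof}

The next lemma controls the last defects when we complete a non-empty set.

\begin{lemma}\label{L:completion}
Let $\max(b,r_0,4)\leq r\leq g-2$. Let $S$ be a random independent set of monomials. Assume that each member has a factor in $V_{r+1}$, except possibly $x_{r+2}^2$ when $r+2\leq g-2$. Consider the inequalities
\begin{equation}\label{E:tail}
\delta_i\leq2\quad(r<i\leq g-2),\qquad\delta_{g-1}\leq4.
\end{equation}
\begin{enumerate}
\item If $S$ consists of monomials of $V_rV_{r+1}$, then its completion satisfies \eqref{E:tail} and $\beta_r\geq3r+1$.
\item Suppose that on average at least $3r$ members of $S$ are monomials of $V_{r+1}^2$, and that all members but at most one, $\mu$, are monomials of $V_{r+2}^2$. In the Veronese case with $r=4$, suppose that $\mu\notin V_6^2$. Then the completion satisfies \eqref{E:tail}, provided that $\mu$ does not involve $x_g$ or that $V_{g-1}$ has no base points.
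\item If the last proviso in \textup{(2)} fails, complete $S$ in the plain order. Then \eqref{E:tail} holds, except that we only have $\delta_{g-2}\leq\max(2,\,3g-6-\alpha_{g-2})\leq3$.
\end{enumerate}
\end{lemma}
\begin{proof}
The count behind \eqref{E:beta} is valid for $i>r$, and in case (1) also for $i=r$. It gives $\beta_i\geq3i+1$ for these $i\leq g-2$, except that in case (3) we only get $\beta_{g-2}\geq3g-6$.

We also have $\alpha_i\geq3i-3$ for $r<i\leq g-2$. In case (1), this holds because $\alpha_i=n_i$. Otherwise it is assumed for $i=r+1$. For $i\geq r+2$ it follows from $\alpha_i\geq n_i-1$ and Lemma \ref{L:squares}, with $\alpha_6=15$ in the Veronese case.

It remains to count the factors $x_g$. If no member of $S$ involves $x_g$, then at most three members of the completion do. In case (2) with $r+2=g$, the same follows on average from $\alpha_{g-1}\geq3r$. In case (3), it follows from $n_{g-1}\geq3g-5$. Finally, suppose that $\mu$ involves $x_g$ and that $V_{g-1}$ has no base points. Then at most four members involve $x_g$. The monomial $x_g^2$ is not among them, as $V_{g-1}V=R$ and $\mu\neq x_g^2$.
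\end{proof}

\section{Projections to ruled surfaces}\label{S:ruled}

The standard basis can have large defects when an initial step of the flag factors through another curve. We now construct bases that spread these defects out.

Let $F$ be a subfield of degree $k\geq4$, and let $r$ be the last index such that $V_r$ has rank at most $2$ over $F$. Assume that $V_r$ is birational. Write $FV_r=F+F\theta$, so that $\theta$ has degree $k$ over $F$, and set
\[
E_l=F+F\theta+\dots+F\theta^l,\qquad E_{-1}=0.
\]
Elements of $E_l\smallsetminus E_{l-1}$ are said to have \emph{level} $l$. For $l<k$ we identify $E_l/E_{l-1}$ with $F$, compatibly with multiplication. After adding earlier vectors to each $x_i$, we may assume that the basis vectors of level $l$ are linearly independent over $\CC$ modulo $E_{l-1}$.

In order of appearance, the vectors $x_1,\dots,x_r$ are $u_1=1,u_2,\dots,u_X$ of level $0$, and $v_1,\dots,v_Y$ of level $1$. We may take $\theta=v_1$. Set
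\[
U=\langle u_1,\dots,u_X\rangle,\qquad D=X-2Y,\qquad \eta=x_{r+1}.
\]
An index $i\leq r$ has \emph{type} $(x,y)$ if $V_i=\langle u_1,\dots,u_x,v_1,\dots,v_y\rangle$.

In this section we assume that $X\geq2$ and that $\eta$ has level $2$. Call an integer $t\geq0$ \emph{admissible} if either $t=2Y-1<X$, or $t$ is even and
\[
2(X-Y-1)\leq t\leq\min(2Y-2,X-1).
\]

\begin{prop}\label{P:construction}
For each admissible $t$, there is a random set $S_t$ of monomials of $V_rV_{r+1}$, with
\[
2X-1,\qquad X+Y-1,\qquad \max(X,2Y-1),\qquad Y
\]
members of levels $0,1,2,3$ respectively. The members of level $l$ are independent modulo $E_{l-1}$. Any basis containing $S_t$ has $\delta_i\leq\varphi(x)+\psi(y)$ for $i$ of type $(x,y)$, where:
\begin{enumerate}
\item $\varphi(x)\leq2$ for $x<X$, and $\varphi(1)\leq3/2$ if $t>0$.
\item $\varphi(X)=X-Y+3-t/2-\max(D+1,0)$.
\item $\psi(0)=0$ and $\psi(Y)=3-X+t$.
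\item For $0<y<Y$, we have $\psi(y)=0$ if $2y<t$, $\psi(y)=1/2$ if $2y=t$, and $\psi(y)\leq\max(0,t+2-X)\leq1$ if $2y>t$.
\end{enumerate}
\end{prop}
\begin{proof}
We use the following consequence of \eqref{E:rank}. Take two ordered independent sets in $F$, and a monotone lattice path starting at $(1,1)$. Then we can choose independent products, one for each point $(a,c)$ of the path, whose factors have indices at most $a$ and $c$. Indeed, the products available at the $\nu$-th point span at least $\nu$ dimensions. The \emph{diagonal path} is $(1,1),(1,2),(2,2),(2,3),\dots$.

At level $0$, use the diagonal path for the products $u_au_c$. This gives at least $4x-1$ factors among $u_1,\dots,u_x$, or $4X-2$ if $x=X$.

At level $1$, use the path for the products $u_av_c$ that passes from $c=y$ to $c=y+1$ at $a=\xi_y$. Here $\xi_Y=X$, and for $y<Y$,
\[
\xi_y=\begin{cases}
2y+1\text{ or }2y+2&\text{if }2y<t,\\
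\min(X,\ y+1+t/2)&\text{if }2y\geq t.
\end{cases}
\]
In the first line, a single fair coin toss decides for all $y$. Let $N(x)$ be the expected number of $y<Y$ with $\xi_y\leq x$. On average we obtain at least $x+N(x)$ factors among $u_1,\dots,u_x$, and at least $\bar\xi_y+y-1$ factors among $v_1,\dots,v_y$, where $\bar\xi_y$ is the mean of $\xi_y$.

At level $2$, let $\tau$ be $0$ or $t$ with equal probability. Take $u_1\eta,\dots,u_\tau\eta$. Then add one product $v_av_c$ for each point of the diagonal path numbered $\tau+1,\dots,2Y-1$. Finally, for each $\nu$ with $2Y\leq\nu\leq X$, add one product $u_a\eta$ with $a\leq\nu$. Each choice is possible, because the $\nu$-th member is taken from a space of dimension at least $\nu$.

At level $3$, take $v_1\eta,\dots,v_Y\eta$.

Write $[\,\cdot\,]$ for $1$ or $0$ according as a statement holds or not. Subtracting these counts from $6x+6y$, we get
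\begin{align*}
\varphi(x)&=x+1-N(x)-\tfrac12\min(x,t)-\max(x-2Y+1,0)+[x=X],\\
\psi(y)&=2-\bar\xi_y+\tfrac12\bigl(\min(t,2y-1)+\min(t,2y)\bigr)+[y=Y]\qquad(y\geq1).
\end{align*}
The statements on $\psi$ follow at once. We have $N(1)=0$, $N(x)=x/2-1$ for $2\leq x\leq t$, and $N(X)=Y-1$. For $t<x<X$, we have $N(x)=x-1-t/2$ if $t$ is even, and $N(x)=Y-1$ if $t=2Y-1$. This gives the statements on $\varphi$.
\end{proof}

Our default choice of $t$ is the following admissible value.
\begin{equation}\label{E:table}
\begin{array}{c|c|c|c}
&t&\varphi(X)&\psi(Y)\\ \hline
D\geq1&2Y-1&5/2&\leq1\\
D=0&2Y-2&3&1\\
D=-1&2Y-2&3&2\\
D\leq-2,\ X\geq Y&2(X-Y)&3&3+D\\
X<Y&0&\leq2&3-X
\end{array}
\end{equation}
We also note that
\begin{equation}\label{E:size}
|S_t|=3r+\max(X-Y-2,\ Y-3).
\end{equation}

\section{Curves of gonality at least five}\label{S:proof}

We now prove Theorem \ref{T:main} by verifying Proposition \ref{P:criterion} for an arbitrary flag.

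\subsection{Reductions}
Let $F_b$ be the field generated by $V_b$. Suppose that it has degree $k\leq3$ and genus $h$. Then $V_b$ comes from a linear series of degree $d\leq(2g-2)/k<3h$. Hence $b\leq\max(h,d-h+1)\leq2h$, and Proposition \ref{P:covers} applies. So we may assume that $F_b$ has degree at least $4$.

If $V_{r_0+1}$ has rank at most $2$ over $F_b$, let $F=F_b$; this field is then irrational. Otherwise let $F=F_0$. Define $r$ as in Section \ref{S:ruled}. In either case $r\geq r_0$ and $b<r\leq g-2$, so $V_r$ is birational.

Let $\ell$ be the last index with $V_\ell\subset F$. By Lemmas \ref{L:squares} and \ref{L:standard}, the standard basis meets the required bounds for all $i>\ell$. It is good in each of the following three cases.
\begin{itemize}
\item If $\ell=1$, it contains $x_1^2,x_1x_2,x_1x_3$, so $\delta_1\leq2$.
\item If $\ell=2$ and $r\leq4$, the same is true. Moreover $\alpha_2=3$ and $\beta_2\geq n_5-6\geq7$, so $\delta_2\leq2$.
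\item If $\eta\notin E_2$, it contains $x_av_1$ and $x_a\eta$ for all $a\leq\ell$. Hence $\alpha_i+\beta_i\geq2(2i-1)+2i$ for $i\leq\ell$.
\end{itemize}
We therefore assume that $\eta$ has level $2$, that $\ell\geq2$, and that either $r\geq5$, or $r=4$ and $\ell=3$. Every type $(x,y)$ with $y>0$ then has $x\geq2$.

\subsection{The irrational case}
Here $U$ generates $F$ and $X\geq3$. Replace the members of $S_t$ of level $0$ by the standard basis of $U^2$, formed from $u_1,\dots,u_X$. The count \eqref{E:genus} applies to $U$. It lowers $\varphi(x)$ by at least $1$, and $\varphi(X)$ by at least $2$.

If $D\neq-1$, the default $t$ now gives $\varphi\leq1$ and $\psi\leq1$.

If $D=-1$, take $t=2Y-4$. If $t>0$, also raise $\xi_{Y-2}$ from $t+1$ to $t+2$. This lowers $\psi(Y-2)$ by $1$ and raises $\varphi(t+1)$ by $1$. We obtain $\varphi\leq2$ and $\psi\leq0$.

In both cases the completion is good, by Lemma \ref{L:completion}(1).

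\subsection{The rational case}
Now $k\geq5$, so the levels $0,\dots,4$ are all distinct. By Lemma \ref{L:rank}, $V\not\subset E_2$. Set $z=x_{r+2}$.

\subsubsection*{Case 1: $X<Y$} Take $t=0$. Then $\varphi\leq2$ and $\psi\leq0$, except that $\psi(Y)=1$ when $X=2$. This exception affects only $i=r$, where $\alpha_r\geq3r-3$ by construction. The completion of $S_0$ is good by Lemma \ref{L:completion}(1).

\smallskip
In the remaining cases $X\geq\max(3,Y)$. We will enlarge $S_t$ to a set $S$ satisfying the hypotheses in the first two sentences of Lemma \ref{L:completion}(2), with $\delta_i\leq2$ for $i\leq r$. There is one exception in genus $10$, which we treat directly.

\subsubsection*{Case 2: $(X,Y)=(3,2)$} The set $S_0$ has $\varphi\leq(2,2,4)$ and $\psi\leq0$. Add $\eta^2$, which has level $4$. We now have $15=3r$ monomials of $V_6^2$, of which $12$ lie in $E_2$ and $14$ lie in $E_3$. It suffices to add two more monomials with a factor in $U$.

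Let $j\geq7$. If $V_j\subset E_2$, then $UV_j\subset E_2$ has dimension at least $j+6$, by \eqref{E:rank}. If $V_j\subset E_3$ has rank $4$, then $UV_j\subset E_3$ has dimension at least $j+8$. Either way, $UV_j$ supplies $j-6$ new monomials. If $x_j\notin E_3$, then $Ux_j$ supplies two. So we can take one monomial from $UV_7$ and another, $\mu$, from $UV_8$, provided that $g\geq8$.

If $z\notin E_2$ and we are not in the Veronese case, we avoid $x_8$ as follows. Since $n_6\geq16$, there is a new monomial in $V_6^2$. It has a factor in $U$ and lies in $E_2$, because all six monomials in $v_1,v_2,\eta$ have been chosen. A second new monomial comes from $Uz$, modulo $E_2$. This covers $g=7$.

\subsubsection*{Case 3: all other pairs, unless $D=-2$ and $z$ has level $2$}
By \eqref{E:size}, we have $|S_t|\geq3r$.

If $z\notin E_3$, take the default $t$ and add $u_1z,\dots,u_Xz$. This lowers the defect of type $(x,y)$ by $x$, which suffices by \eqref{E:table}.

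Suppose that $z$ has level $l\leq3$. We have three kinds of additional monomials. They occur at different levels, or are visibly independent, so they can be used together.
\begin{enumerate}
\item[(a)] \emph{A monomial of level $l$ with a factor in $U$.} Multiply $U$ by the vectors of level $l$ in $V_{r+2}$. Modulo $E_{l-1}$, the products span at least $2X$, $X+Y$, $X+1$, $X$ dimensions for $l=0,1,2,3$. So a new monomial exists unless $l=2$ and $D\leq-2$, or $l=3$ and $X=Y$. It lowers $\varphi(X)$ by $1$.
\item[(b)] \emph{If $D\leq-1$, a monomial of level $l+1$ with a factor $v_c$.} For $l=0,1,2$, the corresponding products span at least $X+Y$, $2Y$, $Y+1$ dimensions modulo $E_l$, so one of them is new. For $l=3$, take $v_2z$. This lowers $\psi(Y)$ by $1$.
\item[(c)] \emph{A monomial $\mu\notin E_3$.} Let $\zeta$ be the first basis vector outside $E_2$. Take $\mu=v_1\zeta$ if $\zeta\in E_3$, and $\mu=u_1\zeta$ otherwise. This lowers every defect of type $(x,y)$ with $y>0$ by $1$.
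\end{enumerate}

If (a) is available, take the default $t$. Add (a), add (b) if $D=-1$, and add (c) if $t>0$. When $t=0$ we have $X=Y\geq3$, and so $\psi\leq0$ already. By \eqref{E:table}, all defects with $i\leq r$ are at most $2$.

If (a) is not available, then $D\leq-3$. The value $t=2(X-Y+1)$ is admissible, with $\varphi(X)=2$ and $\psi(Y)=D+5\leq2$. Adding (b) and (c) gives the same conclusion.

One adjustment is needed in the Veronese case when $r=4$ and $z\in E_2$. There we replace $\mu$ by a monomial of $V_4x_7$ that does not lie in $V_6^2$. It exists because $n_7-n_6\geq4$. It serves the same purpose, because $i=4$ is the only index with $y>0$.

\subsubsection*{Case 4: $D=-2$ and $z$ has level $2$}
Here $Y\geq3$. The default value $t=2Y-4$ has $\varphi(X)=3$, $\psi(Y-2)=1/2$, $\psi(Y)=1$, and $\psi\leq0$ otherwise.

Replace the members of level $3$ using a lattice path for the products of $v_1,\dots,v_Y$ with $\eta,z$. Let the path pass from $\eta$ to $z$ at $v_{Y-2}$ or at $v_Y$, with equal probability. Level $3$ now has $Y+1$ members, and $\psi\leq0$ everywhere. On average we have lost at most one monomial of $V_{r+1}^2$. We restore the count by adding $\eta^2$.

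It remains to add a monomial $\mu$ with a factor in $U$. Consider $z'=x_{r+3}$, which exists because $V\not\subset E_2$.
\begin{itemize}
\item If $z'$ has level $0$ or $1$, argue as in (a).
\item If $z'$ has level $2$, use $X+2>2Y-1$.
\item If $z'\notin E_3$, use $X>1$.
\item If $z'$ has level $3$ and $Y\geq4$, use $X>Y+1$.
\end{itemize}
We are left with $(X,Y)=(4,3)$ and $z'=x_{10}$ of level $3$.

If $g\geq11$, first add $\eta z$ and $z^2$, so that $\alpha_9\geq25$. Then obtain $\mu$ from $x_{11}$ as above. If $x_{11}$ has level $3$, use $X+1>Y+1$. If $x_{11}\notin E_3$, use $X>3$.

If $g=10$, complete the set without $\mu$. We have $\delta_1\leq3/2$, and the only defects violating goodness are those of type $(4,y)$, which are at most $3$. By \eqref{E:rank}, $UV\subset E_3$ has dimension at least $22$. The monomials $v_cz'$ have level $4$. Hence $\dim V_iV\geq22+y=18+i$ for these indices, and Proposition \ref{P:criterion}(2) applies.

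\subsection{Conclusion}
By Lemma \ref{L:completion}(2), the completion of $S$ is good, unless $\mu$ involves $x_g$, lies outside the monomials of $V_{r+2}^2$, and $V_{g-1}=\HH^0(K_C-P)$ for some point $P$. Inspecting the constructions, we see that such a $\mu$ occurs in only three situations.

The first is Case 2 in the Veronese case with $g=8$. There $V_{g-1}$ has no base points, by Lemma \ref{L:squares}.

The second is the last part of Case 4 with $g=11$. There $\alpha_9\geq25$, so Lemma \ref{L:completion}(3) gives a good basis.

The third is $V_{g-1}\subset E_2$. By Lemma \ref{L:rank}(3), $C$ is then a smooth plane sextic, and $g=10$. We are in Case 3 or 4 with $t>0$, so $\delta_1\leq3/2$. Lemma \ref{L:completion}(3) gives a basis satisfying Proposition \ref{P:criterion}(2).

This completes the proof of Theorem \ref{T:main}. \qed

\section{Slopes and double covers}\label{S:slopes}

\begin{proof}[Proof of Corollary \ref{C:applications}]
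The quotient $G$ separates stable orbits, and the curves in question are cut out by their quadrics. So the dominant map $\M_g\dashrightarrow G$ is injective on these curves. They include a dense open set by Theorem \ref{T:petri}, which gives (1).

Fedorchuk and Jensen showed, by the method of Cornalba and Harris \cite{CH}, that $\delta\leq(7+6/g)\lambda$ whenever the general fiber has semistable $2^{nd}$ Hilbert point \cite[Theorem 1.2]{FJ}. Together with Theorem \ref{T:main}, this gives (2).
\end{proof}

The following example extends the computation for bielliptic curves in \cite{FJ}.

\begin{example}\label{E:double}
Let $C$ be a non-hyperelliptic double cover of a curve $B$ of genus $h\geq2$, with $g>5h$. The anti-invariant differentials form a subspace $V^-=\HH^0(B,L)$ of dimension $g-h$, where $\deg L=g-1$. Hence $\dim(V^-)^2\leq2g-1-h$. For a flag with $V_{g-h}=V^-$, every monomial basis has
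\[
\delta_{g-h}-\frac{6(g-h)}{g}\ \geq\ g-5h-2+\frac{6h}{g}\ >\ 0.
\]
By \eqref{E:weight}, the $2^{nd}$ Hilbert point of $C$ is not semistable. By the Castelnuovo-Severi inequality, such curves can have arbitrarily large gonality. So no fixed lower bound on the gonality can replace the assumption on covers in Theorem \ref{T:main}.
\end{example}

\end{document}
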